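\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\U}{{\mathbf U}}
\newcommand{\Ui}{{\mathbf U}^\imath}
\newcommand{\I}{{\mathbb I}}
\newcommand{\Ib}{\I_\bullet}
\newcommand{\Iw}{\I_\circ}
\newcommand{\Is}{\I_\circ^{\mathrm{split}}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\vs}{\varsigma}
\newcommand{\texti}{\texorpdfstring{$\imath$}{i}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
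\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Solutions of the reflection equation and {\texti}quantum groups]{A classification of solutions of the reflection equation by {\texti}quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every invertible solution of the constant reflection equation comes from an $\imath$quantum group. This holds in all finite types for all nontrivial simple modules, and for universal solutions in all symmetrizable Kac-Moody types. We obtain the same conclusion for symmetrizable solutions with spectral parameter, in all affine types and for all nontrivial finite-dimensional simple modules. For vector representations, these statements were conjectured by Regelskis and Vlaar. The generators of the $\imath$quantum group are recovered from the solution with the help of the adjoint action, and the $\imath$Serre relations determine which parameters occur.
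\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A Satake diagram $(\I=\Iw\cup\Ib,\tau)$ and a choice of parameters determine a right coideal subalgebra $\Ui$ of the quantum group $\U$, known as an $\imath$quantum group \cite{Let99,Ko14}. The construction also works for the slightly larger class of generalized Satake diagrams \cite{RV20}. The generators $B_j$ of $\Ui$ satisfy inhomogeneous versions of the $q$-Serre relations \cite{CLW21,KY21}. Carlini \cite{Car23} explained the $\imath$Serre relations among these by viewing $B_jK_j$ as a sum of two extremal vectors for the adjoint action.

The first families of $\imath$quantum groups (see \cite{Nou96}) were built from solutions of the reflection equation of Cherednik and Sklyanin \cite{Ch84,Skl88},
\begin{equation}\label{eq:RE}
\cK_1R_{21}\cK_2R_{12}=R_{21}\cK_2R_{12}\cK_1\colon V\otimes V\longrightarrow W\otimes W .
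\end{equation}
Here $R$ is the universal $R$-matrix and $\cK\colon V\to W$ is a linear isomorphism between two $\U$-modules. The ordinary equation is the case $W=V$. The twisted equations are the cases where $W$ is a dual or a diagram twist of $V$. It is now known that every $\imath$quantum group produces solutions \cite{BW18,BK19,AV22}, and that affine $\imath$quantum groups produce solutions with spectral parameter \cite{AV25a}.

Much less is known about the converse. Complete lists of solutions were found by direct computation for the vector representation in type $A$, by Mudrov \cite{Mud02} in the constant case and by Regelskis and Vlaar \cite{RV18} in the spectral case. Regelskis and Vlaar conjectured that generalized Satake diagrams account for the constant solutions in vector representations \cite{RV20}. They made the same conjecture for symmetrizable spectral solutions in the vector representations of the classical affine types \cite{RV16}.

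In this paper we prove the converse, uniformly in the type and in the representation. Theorem~\ref{thm:constant} classifies all invertible solutions of \eqref{eq:RE} when $\U$ has finite type and no simple factor acts trivially on $V$. Each of them is the $K$-matrix of an $\imath$quantum group, followed by an isomorphism of $\U$-modules. The same theorem classifies the universal solutions in every symmetrizable Kac-Moody type. Theorem~\ref{thm:spectral} treats all affine types and all nontrivial finite-dimensional simple modules $V$. It says that a symmetrizable solution, or more generally a \emph{balanced} one, is up to a scalar the unique intertwiner of an affine $\imath$quantum group. There are also unbalanced spectral solutions, such as the triangular ones for $\widehat{\mathfrak{sl}}_2$, and we do not classify those.

In both theorems the parameters $\kappa_j$ are constrained precisely by the requirement that they satisfy the $\imath$Serre relations as scalars. This allows some special values outside the parameter set of \cite{Ko14}, of the kind found in \cite{BB10}.

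Our starting point is Sklyanin's observation that $\cK$ commutes with the matrix entries of $R_{21}\cK_2R_{12}$; the coideal subalgebra which they generate was studied in \cite{KS09}. As in the theory of prime ideals of quantum function algebras \cite{Jos95}, extremal entries are Cartan elements. We use these to produce an involution of the Cartan subalgebra. The neighbouring entries lie in the adjoint modules of the kind used in \cite{Car23}, and they turn out to be the generators $B_j$.

Section~\ref{sec:prelim} fixes notation and lists the results that we quote. In Section~\ref{sec:reform} we rewrite the reflection equation as a commutation property and derive the constraints on diagrams and parameters. Constant solutions are classified in Section~\ref{sec:constant}, and spectral solutions are treated in Section~\ref{sec:spectral}.

\section{The setting}\label{sec:prelim}

\paragraph{\bf Quantum groups.}
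We work over the algebraic closure $\F$ of $\mathbb C(q)$, with a compatible choice of rational powers of $q$. Fix a Cartan datum $(\I,\cdot)$ with Cartan matrix $(a_{ij})$, and put $q_i=q^{i\cdot i/2}$. Let $\{\alpha_i\}$ be the standard basis of $\Q[\I]$ and let $Q^+=\sum_i\mathbb N\alpha_i$. We write $\mu\le\nu$ if $\nu-\mu\in Q^+$. Let $\fh$ be a finite-dimensional $\Q$-vector space with a nondegenerate symmetric form and a linear map $\Q[\I]\to\fh$ such that $(\alpha_i,\alpha_j)=i\cdot j$. We consider two cases.
\begin{itemize}
\item In the \emph{constant case}, $\Q[\I]\to\fh$ is injective. In finite type we take $\fh=\Q[\I]$.
\item In the \emph{spectral case}, $\I$ is irreducible of affine type and $\fh$ is the quotient of $\Q[\I]$ by the radical of the form. Thus $\fh$ is positive definite.
\end{itemize}

The quantum group $\U$ has generators $E_i,F_i$ ($i\in\I$) and $K_\beta$ ($\beta\in\fh$), with the usual relations \cite{Lus93}. We put $K_i=K_{\alpha_i}$, and use the comultiplication
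\[
\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i .
\]
The adjoint action is given by $\ad(E_i)u=E_iu-K_iuK_i^{-1}E_i$ and $\ad(F_i)u=(F_iu-uF_i)K_i$. The subalgebras $\U^\pm$ are graded by $\pm Q^+$, and $\U^{\ge0}$ is generated by $\U^+$ and the $K_\beta$. All modules are weight modules, with $K_\beta$ acting on vectors of weight $\mu$ by $q^{(\beta,\mu)}$.

For $Y\subset\I$, let $\U_Y$ be generated by the $E_i,F_i,K_i^{\pm1}$ with $i\in Y$, and let $Q_Y=\sum_{i\in Y}\mathbb Z\alpha_i$. If $Y$ has finite type, $w_Y$ is the longest element of its Weyl group and $T_{w_Y}$ is Lusztig's automorphism $T''_{w_Y,1}$.

The universal $R$-matrix is $R=q^\Omega\sum_pf_p\otimes e_p$. Here $q^\Omega$ acts by $q^{(\mu,\nu)}$ on weights $(\mu,\nu)$, and $\{e_p\}$, $\{f_p\}$ are dual bases of $\U^+$, $\U^-$, of weights $\beta_p$, $-\beta_p$. The sum begins with $1\otimes1+\sum_i(q_i-q_i^{-1})F_i\otimes E_i$. We have
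\[
R\Delta=\Delta^{\mathrm{op}}R,\qquad(\Delta\otimes\id)R=R_{13}R_{23},\qquad(\id\otimes\Delta)R=R_{13}R_{12}.
\]
For a linear functional $\phi$ on a weight space of $\U^-$, respectively $\U^+$, put $e(\phi)=\sum_p\phi(f_p)e_p$, respectively $f(\phi)=\sum_p\phi(e_p)f_p$.

\begin{lemma}\label{lem:ad}
Let $Y$ have finite type and let $k\notin Y$. Then $M_k^+=\ad(\U_Y)(E_k)$ and $M_k^-=\ad(\U_Y)(F_kK_k)$ are finite-dimensional simple $\U_Y$-modules, with highest weight vectors $T_{w_Y}(E_k)$ and $F_kK_k$. Moreover, for $\beta\in\alpha_k+Q_Y$:
\begin{enumerate}
\item if $\phi\in(\U^-_{-\beta})^*$ vanishes on $F_i\U^-$ for all $i\in Y$, then $e(\phi)\in M_k^+$;
\item if $\phi\in(\U^+_{\beta})^*$ vanishes on $\U^+E_i$ for all $i\in Y$, then $f(\phi)K_\beta\in M_k^-$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is a well-known consequence of the $q$-Serre relations; see \cite[\S3]{Ko14}. Note that $M_k^+\subset\U^+$ and $M_k^-\subset\bigoplus_\beta\U^-_{-\beta}K_\beta$. From $R\Delta=\Delta^{\mathrm{op}}R$ we get
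\begin{align*}
[e(\phi),F_i]&=K_i\,e(\phi(F_i\,\cdot\,))-e(\phi(\,\cdot\,F_i))K_i^{-1},\\
[E_i,f(\phi)]&=f(\phi(\,\cdot\,E_i))K_i-K_i^{-1}f(\phi(E_i\,\cdot\,)).
\end{align*}
If $e(\phi)\in M_k^+$ and $i\in Y$, then $\ad(F_i)e(\phi)\in\U^+$, which forces $\phi(F_i\,\cdot\,)=0$. So $M_k^+$ lies in the span of the $e(\phi)$ described in (1). This span is dual to the part of $\U^-/\sum_{i\in Y}F_i\U^-$ with weights in $-\alpha_k+Q_Y$. That part is spanned by $F_k\U_Y^-$, and $F_kF_i^{1-a_{ik}}$ vanishes in it. Hence its dimension is at most
\[
\dim \U_Y^-\Big/\sum_{i\in Y}F_i^{1-a_{ik}}\U_Y^-=\dim M_k^+ .
\]
This gives (1). Part (2) follows in the same way from $\ad(E_i)(f(\phi)K_\beta)=[E_i,f(\phi)]K_\beta$.
\end{proof}

\paragraph{\bf Data for {\texti}quantum groups.}
A \emph{datum} consists of the following:
\begin{itemize}
\item a subset $\Ib\subset\I$ of finite type, with complement $\Iw$ and longest element $w_\bullet$;
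\item an isometric involution $\tau$ of $\fh$ which permutes the $\alpha_i$ and satisfies $\tau\alpha_i=-w_\bullet\alpha_i$ for $i\in\Ib$;
\item scalars $\vs_j\in\F^\times$ and $\kappa_j\in\F$ for $j\in\Iw$, with $\kappa_j=0$ unless $j$ lies in $\Is=\{j\in\Iw:\tau j=j,\ w_\bullet\alpha_j=\alpha_j\}$.
\end{itemize}
Put $\theta=-w_\bullet\tau$ and $\U_\bullet=\U_{\Ib}$. The algebra $\Ui$ is generated by $\U_\bullet$, the $K_\beta$ with $\theta\beta=\beta$, and
\[
B_j=F_j+\vs_jT_{w_\bullet}(E_{\tau j})K_j^{-1}+\kappa_jK_j^{-1}\qquad(j\in\Iw).
\]
We also put $B_i=F_i$ for $i\in\Ib$. Let $\mathcal M$ be the subalgebra generated by $\U_\bullet^+$ and the $K_\beta$ with $\theta\beta=\beta$. Then $\Ui$ is a right coideal, and \cite[\S5]{Ko14}
\begin{equation}\label{eq:coproduct}
\Delta(B_k)-B_k\otimes K_k^{-1}-1\otimes F_k\in\mathcal M\otimes\U^{\ge0}\qquad(k\in\I).
\end{equation}

For $k\in\Is$, $n\geq0$ and $l=\lfloor n/2\rfloor$, the $\imath$-divided powers are the polynomials
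\begin{align*}
u^{(n)}_{\bar1}&=\frac{u^{n-2l}}{[n]_k^!}\prod_{m=1}^l\big(u^2-q_k\vs_k[2m-1]_k^2\big),\\
u^{(n)}_{\bar0}&=\frac{u^{n-2l}}{[n]_k^!}\prod_{m=1}^l\big(u^2-q_k\vs_k[n-2m]_k'^{\,2}\big),
\end{align*}
where $[n-2m]'_k$ means $[n-2m]_k$ for even $n$ and $[n-2m+1]_k$ for odd $n$. For distinct $j,k\in\Is$, define the noncommutative polynomial
\[
\cS_{kj}(u,u')=\sum_{r+s=1-a_{kj}}(-1)^r\,u^{(s)}_{\overline{a_{kj}}}\;u'\;u^{(r)}_{\bar0}.
\]
With $B_j^0=B_j-\kappa_jK_j^{-1}$, the $\imath$Serre relation \cite{CLW21,Car23} is
\begin{equation}\label{eq:iSerre}
\cS_{kj}(B^0_k,B^0_j)=0 .
\end{equation}

\begin{definition}
A datum is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(A1)] There is no $j\in\Iw$ with $\tau j=j$ whose connected component in $\Ib\cup\{j\}$ has type $A_2$.
\item[(A2)] $\vs_j=\vs_{\tau j}$ whenever $\alpha_j$ is orthogonal to $\alpha_{\tau j}$ and to all $\alpha_i$, $i\in\Ib$.
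\item[(A3)] $\cS_{kj}(\kappa_k,\kappa_j)=0$ for all distinct $j,k\in\Is$.
\end{enumerate}
\end{definition}

Condition (A1) says that $(\Ib,\tau)$ is a generalized Satake diagram \cite{RV20}, and (A2) is the usual condition on $\vs$ \cite[Lemma 5.3]{Ko14}. Condition (A3) is empty when $a_{kj}$ is even. When $a_{kj}=a_{jk}=-1$, it says that either $\kappa_j=\kappa_k=0$, or
\[
\kappa_l^2=-q_l\vs_l\big/\big(q_l^{1/2}-q_l^{-1/2}\big)^2\qquad\text{for both }l=j,k.
\]

In the constant case, let $\lambda$ be a dominant integral weight and let $L(\lambda)$ be the simple module with highest weight vector $v_\lambda$. Let $L^\tau(\lambda)$ be the simple module of lowest weight $-\tau\lambda$, and fix a nonzero vector $x_\lambda$ in it of the extremal weight $\theta\lambda$. We quote two results on admissible data with $\kappa=0$ in the constant case.
\begin{enumerate}
\item[(Q1)] (\cite[Theorem 7.1]{Ko14}, \cite{KY21}.) The algebra $\Ui$ is generated over $\mathcal M$ by the $B_k$, $k\in\I$. The defining relations are $K_\beta B_k=q^{-(\beta,\alpha_k)}B_kK_\beta$ and $[E_i,B_k]=\delta_{ik}[E_i,F_i]$ for $K_\beta,E_i\in\mathcal M$, together with one relation for each $k\ne j$. The latter expresses the $q$-Serre polynomial in $B_k,B_j$ through shorter words in $B_k,B_j$ with coefficients in $\mathcal M$. For $j,k\in\Is$ it is \eqref{eq:iSerre}.
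\item[(Q2)] (\cite{BW18,BK19}; in this generality \cite[\S\S7--8]{AV22}.) There is a $\Ui$-linear map $L(\lambda)\to L^\tau(\lambda)$ sending $v_\lambda$ to $x_\lambda$. It is the action of the standard universal $K$-matrix, once $L^\tau(\lambda)$ is identified with the pullback of $L(\lambda)$ along the quantum analogue of $\theta$.
\end{enumerate}

\section{Reformulation of the reflection equation}\label{sec:reform}

\subsection{Slices}
In the constant case, $V$ is a direct sum of integrable highest weight modules, $W$ is a direct sum of integrable lowest weight modules, and $\cK\colon V\to W$ is a linear isomorphism. In finite type this includes all finite-dimensional $V$ and $W$. We call $\cK$ a \emph{solution} if it satisfies \eqref{eq:RE}.

In the spectral case, $V$ and $W$ are finite-dimensional. Fix a node $0\in\I$, and let $V(z)=V\otimes\F((z))$, with $E_0,F_0$ acting as $zE_0,z^{-1}F_0$. Define $W(z^{-1})=W\otimes\F((z))$ in the same way with $z^{-1}$ in place of $z$. A \emph{solution} is an $\F((z))$-linear isomorphism $\cK=\cK(z)\colon V(z)\to W(z^{-1})$ such that
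\[
\cK_1(z)R_{21}(zw)\cK_2(w)R_{12}(w/z)=R_{21}(w/z)\cK_2(w)R_{12}(zw)\cK_1(z).
\]
Each $R$ acts on the relevant pair of modules as a power series in the indicated variable. For $W=V$ scalar factors cancel, so any normalization of the trigonometric $R$-matrix gives the same equation.

We grade these two modules by $\Q[\I]$ as follows. Identify $\fh$ with the span of the $\alpha_i$, $i\ne0$, and let $\delta$ be the vector in the radical with $\alpha_0$-coefficient $1$. Give $z$ the weight $\delta$ in $V(z)$ and the weight $-\delta$ in $W(z^{-1})$. Then $E_i$ has weight $\alpha_i$ on both. The image of $\mu\in\Q[\I]$ in $\fh$ is denoted by $\bar\mu$. In the constant case we put $\bar\mu=\mu$.

In both cases let $S=R_{21}\cK_2R_{12}$, with the first tensor factor left in $\U$. Let $y$ be a vector of weight $\mu$ in the source of $\cK$. Let $\eta$ be a functional of weight $\nu$ on the target, meaning that it vanishes on all other weight spaces. The corresponding \emph{slice} is
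\begin{equation}\label{eq:slice}
s(\eta,y)=(\id\otimes\eta)S(1\otimes y)=\sum_{p,r}\eta(f_r\cK e_py)\,K_\nu\,e_r\,K_{\mu+\beta_p}f_p\ \in\U .
\end{equation}
The sum is finite. The reflection equation says precisely that all slices lie in the subalgebra
\[
\cB=\{u\in\U:\cK u=u\cK\}.
\]

The \emph{support} of $\cK$ is the set of pairs $(\mu,\nu)$ such that $\cK$ has a nonzero component from weight $\mu$ to weight $\nu$. Let $\fa\subset\fh$ be the span of the differences $\bar\mu-\bar\nu$ over the support, and let $\ft=\fa^\perp$. Then $K_\beta\in\cB$ if and only if $\beta\in\ft$. Conjugation by these elements shows that $\cB$ is graded by $\fh/\fa$.

Whenever $\fh=\ft\oplus\fa$, we let $\theta$ be the isometry which is $1$ on $\ft$ and $-1$ on $\fa$. We then have
\begin{equation}\label{eq:corner}
(\mu,\nu)\text{ lies in the support and }K_{\mu+\nu}\in\cB\quad\Longrightarrow\quad\bar\nu=\theta\bar\mu .
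\end{equation}

The next lemma is the usual fusion procedure.

\begin{lemma}\label{lem:fusion}
In the constant case, every solution $V\to W$ extends to a solution $\bigoplus_{n\ge1}V^{\otimes n}\to\bigoplus_{n\ge1}W^{\otimes n}$.
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the algebra generated by the slices of $\cK$. It is a right coideal, since $(\Delta\otimes\id)S=R_{32}S_{13}R_{23}$. Call an isomorphism $\cK'\colon V'\to W'$ \emph{good} if it commutes with $\mathcal C$ and its slices lie in $\mathcal C$. Good maps are solutions, $\cK$ is good, and direct sums of good maps are good.

Let $\cK'$ and $\cK''$ be good, and let $P$ be the flip. The isomorphism
\[
P\,\cK''_2R_{12}\cK'_1\colon V'\otimes V''\to W''\otimes W'
\]
commutes with $\Delta(\mathcal C)\subset\mathcal C\otimes\U$. Label the factor $\U$ by $0$. By the Yang-Baxter equation, the operator $S$ of this map is
\[
P\,R_{20}R_{10}\,\cK_2''R_{12}\cK_1'\,R_{02}R_{01}=P\,S''_{02}R_{12}S'_{01}.
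\]
So its slices lie in $\mathcal C$, and it is good.
\end{proof}

\subsection{Constraints on the datum}
The following proposition applies in both cases. The computations for (A2) and (A3) are related to \cite[Lemmas 5.4, 5.5]{Ko14} and \cite{BB10}.

\begin{proposition}\label{prop:adm}
Suppose that $\fh=\ft\oplus\fa$, and that $\Ui\subset\cB$ for a datum with $-w_\bullet\tau=\theta$. Then the datum is admissible.
\end{proposition}
\begin{proof}
For each condition that fails, we exhibit $K_{-\beta}\in\cB$ with $0\ne\beta\in\fa$. This contradicts $\ft\cap\fa=0$.

Suppose that (A1) fails for the component $\{i,j\}$, and write $v=q_i=q_j$. Then $B_j=F_j+\vs_jGK_j^{-1}$ with $G=E_iE_j-v^{-1}E_jE_i$. Using $[G,F_i]=-E_jK_i^{-1}$, $[G,F_j]=v^{-1}E_iK_j$ and the $q$-Serre relations, we find
\[
B_j^2F_i-[2]_iB_jF_iB_j+F_iB_j^2=\vs_j\Big(vE_iF_i-v^{-1}F_iE_i+[2]_i\frac{K_i^{-1}-K_i^{-1}K_j^{-2}}{v-v^{-1}}\Big).
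\]
Take $\beta=\alpha_i+2\alpha_j=\alpha_j-\theta\alpha_j$.

In the situation of (A2) we have
\[
(q_j-q_j^{-1})[B_j,B_{\tau j}]=\vs_jK_{\tau j}K_j^{-1}-\vs_{\tau j}K_jK_{\tau j}^{-1}+(\vs_{\tau j}-\vs_j)K_j^{-1}K_{\tau j}^{-1}.
\]
If $\vs_j\ne\vs_{\tau j}$, take $\beta=\alpha_j+\alpha_{\tau j}$.

For (A3), put $\beta=(1-a_{kj})\alpha_k+\alpha_j$. It lies in $\fa$, and $(\beta,\alpha_k)>0$. It suffices to show that
\begin{equation}\label{eq:shifted}
\cS_{kj}(B_k,B_j)=\cS_{kj}(\kappa_k,\kappa_j)K_{-\beta}.
\end{equation}
In $\F\langle u,u'\rangle\otimes\U$, consider
\[
\Phi=\cS_{kj}\big(u\otimes K_k^{-1}+1\otimes B_k^0,\ u'\otimes K_j^{-1}+1\otimes B_j^0\big).
\]
Its first factor involves only words with at most $1-a_{kj}$ letters $u$ and at most one letter $u'$. Substituting $B_k^0,B_j^0$ for $u,u'$ turns $\Phi$ into $\Delta(\cS_{kj}(B^0_k,B^0_j))=0$. Comparison of leading terms in $\U^-$ shows that, up to a scalar, \eqref{eq:iSerre} is the only linear relation among such words in $B_k^0,B_j^0$. Hence $\Phi=\cS_{kj}(u,u')\otimes c$ for some $c\in\U$, and the longest words give $c=K_{-\beta}$. Substituting $\kappa_k,\kappa_j$ for $u,u'$ gives \eqref{eq:shifted}.
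\end{proof}

\section{Classification of constant solutions}\label{sec:constant}

\subsection{From a datum to a solution}
We first extend (Q2) to all admissible data. The twist by a character used below is an instance of the tensor $K$-matrix construction of \cite{AV25b}.

\begin{proposition}\label{prop:exist}
For every admissible datum and every dominant integral $\lambda$, there is a unique $\Ui$-linear map $\cK_\lambda\colon L(\lambda)\to L^\tau(\lambda)$ with $\cK_\lambda v_\lambda=x_\lambda$. It is bijective, and its slices lie in $\Ui$.
\end{proposition}
\begin{proof}
Suppose first that such a map $\cK$ is given. The \emph{depth} of a weight of $L(\lambda)$ or $L^\tau(\lambda)$ is the number of simple roots from $\Iw$ in its difference from the highest or lowest weight, respectively. The subspaces of depth at most $d$ in the two modules have the same finite dimension.

Up to terms which do not increase depth, $B_j$ acts as $F_j$ on $L(\lambda)$ and as $\vs_jT_{w_\bullet}(E_{\tau j})K_j^{-1}$ on $L^\tau(\lambda)$. Also $E_{\tau j}\in\U_\bullet T_{w_\bullet}(E_{\tau j})\U_\bullet$ by Lemma~\ref{lem:ad}. By induction on $d$, the two subspaces of depth at most $d$ are obtained from $v_\lambda$ and $x_\lambda$ by applying products of elements of $\U_\bullet$ and at most $d$ of the $B_j$. So $\cK$ is unique and bijective.

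For $b\in\Ui$ we have $S\Delta(b)=\Delta(b)S$, because $\cK_2$ commutes with $\Delta^{\mathrm{op}}(b)\in\U\otimes\Ui$. Since $\U^-x_\lambda=\U_\bullet^-x_\lambda$, formula \eqref{eq:slice} gives $s(\eta,v_\lambda)\in\mathcal M$ for all $\eta$. Now apply $S\Delta(B_k)=\Delta(B_k)S$ to $1\otimes y$. By \eqref{eq:coproduct}, if $S(1\otimes y')\in\Ui\otimes L^\tau(\lambda)$ for all $y'\in\U^{\ge0}y$, then the same holds for $y'=F_ky$. By induction on the weight, all slices lie in $\Ui$.

It remains to prove existence, which for $\kappa=0$ is (Q2). Let $\Ui_0$ and $S$ belong to the datum with $\kappa$ replaced by $0$. We claim that there is a character $\chi$ of $\Ui_0$ which agrees with the counit on $\mathcal M$ and $\U_\bullet$ and sends $B_j^0$ to $\kappa_j$.

We check the relations in (Q1), which may be taken homogeneous for the grading by $\fh/\ker(\theta+1)$. The commutation relations clearly hold. A simple root $\alpha_j$ has degree zero exactly when $j\in\Is$, so $\chi$ kills every generator of nonzero degree. Consider the relation for $k\neq j$.
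\begin{itemize}
\item If neither node lies in $\Is$, then $\chi$ agrees with the counit on it.
\item If exactly one node lies in $\Is$, then the relation has nonzero degree, so $\chi$ kills each of its monomials.
\item If both nodes lie in $\Is$, then the relation holds by (A3).
\end{itemize}

By \eqref{eq:coproduct}, the homomorphism $(\chi\otimes\id)\Delta$ fixes $\mathcal M$ and $\U_\bullet$ and sends $B_j^0$ to $B_j$. So its image is $\Ui$. Therefore $(\chi\otimes\id)S$ is a $\Ui$-linear map $L(\lambda)\to L^\tau(\lambda)$. It sends $v_\lambda$ to $x_\lambda$ by \eqref{eq:slice}.
\end{proof}

\subsection{From a solution to a datum}
We call $V$ \emph{ample} if every dominant integral weight has a positive multiple which is the weight of a highest weight vector in some $V^{\otimes n}$. The module $\bigoplus_\lambda L(\lambda)$ is ample in every type. In finite type, $V$ is ample as soon as no simple factor acts trivially. Indeed, every irreducible representation of a semisimple subgroup of $\mathrm{SL}(V)$ occurs in a tensor power of $V$.

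\begin{theorem}\label{thm:constant}
Let $V=\bigoplus_sL(\lambda_s)$ be ample. A linear isomorphism $\cK\colon V\to W$ satisfies the reflection equation \eqref{eq:RE} if and only if
\[
\cK=Z\circ\bigoplus_s\cK_{\lambda_s}
\]
for an admissible datum and an isomorphism of $\U$-modules $Z\colon\bigoplus_sL^\tau(\lambda_s)\to W$.
\end{theorem}

For example, let $\I$ be connected of finite type with longest element $w_0$, and let $\lambda\neq0$. The invertible solutions of the ordinary reflection equation on $L(\lambda)$ are then exactly the nonzero multiples of the maps $\cK_\lambda$, for admissible data with $\tau\lambda=-w_0\lambda$. Taking $V=\bigoplus_\lambda L(\lambda)$ gives the classification of universal solutions in any type.

A map of the stated form commutes with $\Ui$ and has its slices in $\Ui$, so it is a solution. For the converse, fix a solution $\cK$. By Lemma~\ref{lem:fusion}, we may assume that every dominant integral weight has a positive multiple which is a highest weight of $V$ itself. Let $C=\sum_i\Q_{\ge0}\alpha_i$ be the cone dual to the dominant cone.

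Call a nonzero vector $y\in V_\mu$ \emph{tame} if
\begin{equation}\label{eq:tame}
\sum_r\eta(f_r\cK y)\,K_\nu e_rK_\mu\in\cB
\end{equation}
for every $\nu$ and every functional $\eta$ of weight $\nu$. Highest weight vectors are tame, by \eqref{eq:slice}.

\begin{lemma}\label{lem:theta}
We have $\fh=\ft\oplus\fa$. If $y\in V_\mu$ is tame, then $\cK y$ has a nonzero component $y^\sharp$ of weight $\theta\mu$, and its other components have smaller weights. If $F_iy^\sharp\ne0$, then $\theta\alpha_i\in C$ and $K_i^{-1}E_i\in\cB$.
\end{lemma}
\begin{proof}
Let $\nu$ be a maximal weight occurring in $\cK y$. Then \eqref{eq:tame} gives $K_{\mu+\nu}\in\cB$, so $2\mu=(\mu+\nu)+(\mu-\nu)\in\ft+\fa$. Since the highest weights span $\fh$ and $\ft=\fa^\perp$, we get $\fh=\ft\oplus\fa$. Now \eqref{eq:corner} gives $\nu=\theta\mu$.

Suppose that $F_iy^\sharp\neq0$. Choose $\eta$ of weight $\theta\mu-\alpha_i$ with $\eta(F_iy^\sharp)\ne0$. Only $\beta_r=0$ and $\beta_r=\alpha_i$ contribute to \eqref{eq:tame}. After removing the factor $K_{\mu+\theta\mu}$, we obtain $b=K_i^{-1}(E_i+c)\in\cB$ for some scalar $c$.

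Let $y_1$ be any highest weight vector, of weight $\mu_1$. Then $b\cK y_1=\cK by_1$ is a multiple of $\cK y_1$. Its component of weight $\theta\mu_1+\alpha_i$ shows that $E_iy_1^\sharp=0$. Hence $(\mu_1,\theta\alpha_i)=(\theta\mu_1,\alpha_i)\ge0$. As $\mu_1$ is arbitrary, $\theta\alpha_i\in C$. In particular $\alpha_i\notin\fa$, so the grading of $\cB$ gives $K_i^{-1}E_i\in\cB$.
\end{proof}

Put $Y=\{i\in\I:\theta\alpha_i\in C\}$. Let $y$ be a highest weight vector of regular weight $\mu$, and let $\eta$ be a functional of weight $\nu=\theta\mu$ with $\eta(y^\sharp)\ne0$. For any $j\in\I$, the slice $s(\eta,F_jy)$ is a nonzero multiple of $K_{\mu+\nu}b_j$, where
\begin{equation}\label{eq:bj}
b_j=F_j+\sum_{\beta\in Q^+}u_\beta K_j^{-1}\in\cB .
\end{equation}
Here $u_\beta$ is a multiple of $e(\phi_\beta)$, with $\phi_\beta(f)=\eta(f\cK F_jy)$ for $f\in\U^-_{-\beta}$.

\begin{lemma}\label{lem:weights}
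If $u_\beta\ne0$, then $\alpha_j+\beta\in\fa$. If in addition $\beta\ne0$, then $\beta\le-\theta\alpha_j$.
\end{lemma}
\begin{proof}
Both $(\mu,\nu)$ and $(\mu-\alpha_j,\nu+\beta)$ lie in the support, which gives the first claim. For the second, let $\nu'\ge\nu+\beta$ be a maximal weight of $\cK F_jy$. All weights of $\cK y$ are at most $\nu$. So for $\eta'$ of weight $\nu'$, the slice $s(\eta',F_jy)$ equals $\eta'(\cK F_jy)K_{\mu-\alpha_j+\nu'}$. By \eqref{eq:corner}, $\nu'=\nu-\theta\alpha_j$.
\end{proof}

\begin{lemma}\label{lem:black}
We have $\U_Y\subset\cB$, and $Y$ has finite type.
\end{lemma}
\begin{proof}
Let $i\in Y$, and let $y$ be as above. Since $(\theta\mu,\alpha_i)=(\mu,\theta\alpha_i)>0$, we have $F_iy^\sharp\ne0$. So $K_i^{-1}E_i\in\cB$. As $\theta\alpha_i\in C$, Lemma~\ref{lem:weights} shows that all $u_\beta$ vanish for $j=i$. So $F_i\in\cB$. The identity
\begin{equation}\label{eq:qcomm}
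K_i^{-1}E_i\cdot F_i-q_i^2F_i\cdot K_i^{-1}E_i=\frac{1-K_i^{-2}}{q_i-q_i^{-1}}
\end{equation}
now gives $\alpha_i\in\ft$. Hence $\U_Y\subset\cB$.

It follows that $y^\sharp$ is a $\U_Y$-highest weight vector whose weight is regular for $Y$. It generates a finite-dimensional $\U_Y$-module, because $\U^-$ acts locally finitely on $W$. So $Y$ has finite type.
\end{proof}

\begin{lemma}\label{lem:bottom}
Let $y\in V_\mu$ be any highest weight vector. Then $\cK y=y^\sharp$, and $F_j\U_Yy^\sharp=0$ for $j\notin Y$. In particular, $\U y^\sharp$ is simple with lowest weight $w_Y\theta\mu$.
\end{lemma}
\begin{proof}
If $\beta_p\notin Q_Y$, then $e_p$ kills $\U_Yy$. So on $\U\otimes\U_Yy$ we have $R_{12}=q^\Omega\Theta_Y$, where $\Theta_Y$ is an invertible element of $\U_Y\otimes\mathrm{End}(\U_Yy)$. Since $\U_Y\subset\cB$, the slices of $R_{21}\cK_2q^\Omega=S\Theta_Y^{-1}$ on $\U_Yy$ lie in $\cB$. This says that every nonzero weight vector of $\U_Yy$ is tame.

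For homogeneous $u\in\U_Y$ we have $\cK uy=u\cK y$, and $\theta$ fixes the weight of $u$. Hence $uy^\sharp=(uy)^\sharp$ if $uy\neq0$, and $uy^\sharp=0$ otherwise. Lemma~\ref{lem:theta} now gives $F_j\U_Yy^\sharp=0$ for $j\notin Y$. So the $\U_Y$-lowest weight vector of $\U_Yy^\sharp$ is killed by every $F_k$, which proves the last assertion.

Suppose that $\cK y\neq y^\sharp$, and let $\nu'$ be a maximal weight of $\cK y-y^\sharp$. Then $\theta\mu-\nu'$ is a nonzero element of $\fa$, so it does not lie in $Q_Y\subset\ft$. Thus $\nu'$ is not a weight of $\U^-y^\sharp=\U_Y^-y^\sharp$. Taking $\eta$ of weight $\nu'$ in \eqref{eq:tame} gives $K_{\mu+\nu'}\in\cB$. This contradicts \eqref{eq:corner}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
The isometry $\theta$ fixes $Q_Y$, so it commutes with $w_Y$. Hence $\tau=-w_Y\theta$ is an isometric involution. By Lemma~\ref{lem:bottom} it preserves the dominant cone, and therefore also $C$. So it permutes the extremal rays of $C$, say $\tau\alpha_j=c_j\alpha_{\tau j}$ with $c_jc_{\tau j}=1$. For $i\in Y$ we have $\tau\alpha_i=-w_Y\alpha_i$, so $\tau Y=Y$ and $c_i=1$.

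Fix $j\notin Y$, and take $y$ as in \eqref{eq:bj}. The vector $y^\sharp$ is a $\U_Y$-highest weight vector in a semisimple $\U_Y$-module. So we may choose $\eta$ to vanish on $F_iW$ for all $i\in Y$. Then each $\phi_\beta$ vanishes on $F_i\U^-$ for $i\in Y$. In particular, $u_\beta=0$ for $0\neq\beta\in Q_Y$.

Some $u_\beta$ with $\beta\ne0$ is nonzero. Otherwise $F_j+u_0K_j^{-1}\in\cB$. Since $F_j\cK y=0$, it would follow that $\cK F_jy\in\F\,\cK y$, contrary to the injectivity of $\cK$.

For such a $\beta$, Lemma~\ref{lem:weights} gives $\beta\le-\theta\alpha_j=c_jw_Y\alpha_{\tau j}$. So $c_j$ is a positive integer. The same holds for $c_{\tau j}$, whence $c_j=1$. As $\beta\notin Q_Y$, the difference $-\theta\alpha_j-\beta$ lies in $Q_Y\subset\ft$. It also lies in $\fa$, because $\alpha_j-\theta\alpha_j$ and $\alpha_j+\beta$ do. Therefore $\beta=w_Y\alpha_{\tau j}$.

By Lemma~\ref{lem:ad}, $u_\beta=\vs_jT_{w_Y}(E_{\tau j})$ with $\vs_j\neq0$. The scalar $\kappa_j=u_0$ vanishes unless $\alpha_j\in\fa$, that is, unless $w_Y\alpha_{\tau j}=\alpha_j$. We have thus found a datum with $\Ib=Y$ and $B_j=b_j\in\cB$. It is admissible by Proposition~\ref{prop:adm}.

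Finally, consider a summand $L(\lambda_s)$. By Lemma~\ref{lem:bottom}, there is a $\U$-linear embedding $Z_s\colon L^\tau(\lambda_s)\to W$ with $Z_sx_{\lambda_s}=\cK v_{\lambda_s}$. Both $\cK$ and $Z_s\cK_{\lambda_s}$ are $\Ui$-linear, and $L(\lambda_s)=\Ui v_{\lambda_s}$. So they agree on $L(\lambda_s)$. The sum $Z$ of the $Z_s$ is bijective because $\cK$ is.
\end{proof}

\section{Classification of balanced spectral solutions}\label{sec:spectral}

We now turn to the spectral case. There are no highest weight vectors here, and the leading term of $\cK(z)$ will take their place.

\begin{definition}
Let $Y_E$ be the set of $i\in\I$ such that $K_i^{-1}(E_i+c)\in\cB$ for some $c\in\F$. Let $Y_F$ be the set of $i\in\I$ such that $F_i+cK_i^{-1}\in\cB$ for some $c\in\F$. The solution $\cK$ is \emph{balanced} if $Y_E=Y_F$.
\end{definition}

\begin{remark}\label{rem:sym}
For $a_i\in\F^\times$, let $\varrho$ be the antiautomorphism of $\U$ with
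\[
\varrho(E_i)=a_iF_iK_i,\qquad\varrho(F_i)=a_i^{-1}K_i^{-1}E_i,\qquad\varrho(K_\beta)=K_\beta .
\]
Call a solution with $W=V$ \emph{symmetrizable} if, for some such $\varrho$, it is self-adjoint for a nondegenerate $\varrho$-contravariant form on $V$. In a vector representation, this means that $\cK(z)$ becomes a symmetric matrix after conjugation by an element of the torus. Taking adjoints shows that $\varrho(\cB)=\cB$. Since $\varrho$ exchanges the two kinds of elements in the definition, symmetrizable solutions are balanced. The nondiagonal triangular solutions for $\widehat{\mathfrak{sl}}_2$ in \cite{dVGR94} show that unbalanced solutions exist.
\end{remark}

We need two lemmas. The first is a form of the known fact that finite-dimensional simple modules remain simple over the Borel subalgebra; cf.\ \cite{HJ12}.

\begin{lemma}\label{lem:borel}
Let $V'\subset V$ be spanned by weight vectors. If $V'$ is stable under all the $E_i$, or under all the $F_i$, then it is a submodule.
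\end{lemma}
\begin{proof}
We treat the $E_i$; the other case is symmetric. Let $\sigma\in\fh$ be the sum of the weights of $V'$, with multiplicities. Fix $i$, and let $V'_n$ be the $q_i^n$-eigenspace of $K_i$ in $V'$. The maps $E_i^n\colon V'_{-n}\to V'_n$ are injective for $n\geq0$, so $(\sigma,\alpha_i)\ge0$. A positive combination of all the $\alpha_i$ vanishes in $\fh$. Hence $(\sigma,\alpha_i)=0$ for all $i$, and these maps are bijective.

It follows that every $v\in V'_{-n}$ can be written as $E_iv'+v''$, with $v'\in V'_{-n-2}$ and $E_i^{n+1}v''=0$. Then $F_iv''=0$. So $V'$ is generated under $E_i$ by vectors killed by $F_i$, and it is stable under $F_i$.
\end{proof}

\begin{lemma}\label{lem:pair}
If $i\in Y_E\cap Y_F$, then $E_i,F_i,K_i^{\pm1}\in\cB$.
\end{lemma}
\begin{proof}
Suppose that $K_i^{-1}(E_i+c)$ and $F_i+c'K_i^{-1}$ lie in $\cB$. If $c=c'=0$, use \eqref{eq:qcomm}.

If $c\ne0$, define $g=\sum_{n\geq0}g_nE_i^n$ by $g_0=1$ and $c(q_i^{2n}-1)g_n=-q_i^{2n-2}g_{n-1}$. It acts invertibly on both modules, and $gK_i^{-1}(E_i+c)g^{-1}=cK_i^{-1}$. So $\cK'=g\cK g^{-1}$ commutes with $K_i$. It also commutes with $g(F_i+c'K_i^{-1})g^{-1}$, and hence with the lowest weight component $F_i$ of this operator.

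A map between finite-dimensional $\U_{\{i\}}$-modules which commutes with $K_i$ and $F_i$ also commutes with $E_i$. We apply this over the field $\F((z))$. Then $\cK'$ commutes with $g$, so $\cK=\cK'$ and the claim follows. The case $c'\ne0$ is symmetric.
\end{proof}

\begin{theorem}\label{thm:spectral}
Let $V$ be a finite-dimensional simple module of dimension greater than $1$. Let $\cK(z)\colon V(z)\to W(z^{-1})$ be a balanced solution, for instance a symmetrizable one. Then there is an admissible datum such that
\[
\mathrm{Hom}_{\Ui}\big(V(z),W(z^{-1})\big)=\F((z))\,\cK(z),
\]
where the maps on the left are taken $\F((z))$-linear. In particular, $\cK(z)$ is a scalar multiple of a matrix of rational functions.
\end{theorem}
\begin{proof}
Since $\fh$ is positive definite, $\fh=\ft\oplus\fa$ and $\theta$ is defined. Put $Y=Y_E=Y_F$. By Lemma~\ref{lem:pair}, $\U_Y\subset\cB$, so $\theta$ fixes $\bar\alpha_i$ for $i\in Y$.

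\smallskip
\emph{Step 1: $Y$ has finite type.} It suffices to show that $Y\ne\I$. Suppose that $Y=\I$. A word in the $E_i$ with $m$ letters $E_0$ acts on the two modules by $z^mA$ and $z^{-m}A'$, where $A,A'$ are constant matrices. Then $z^{2m}\cK A\cK^{-1}=A'$, which forces $A'=A=0$ for large $m$. Long words without $E_0$ also act by zero on $V$. So all sufficiently long words act by zero, and some nonzero weight vector is killed by all the $E_i$. By Lemma~\ref{lem:borel} it spans a submodule, contradicting $\dim V>1$.

\smallskip
\emph{Step 2: the leading term.} Define a linear function $h$ on $\Q[\I]$ by $h(\alpha_i)=0$ for $i\in Y$ and $h(\alpha_j)=1$ for $j\notin Y$. Then $h(\delta)>0$. Give the component of $\cK$ from weight $\mu$ to weight $\nu$ the degree $h(\mu)+h(\nu)$. The degrees which occur form a discrete set that is bounded above. Let $d$ be the largest, and let $\cK_0\colon V[z^{\pm1}]\to W[z^{\pm1}]$ be the part of degree $d$. It commutes with $z$ and with $\U_Y$.

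Call a weight vector \emph{primitive} if it is killed by the $E_i$, $i\in Y$. Call a weight functional \emph{primitive} if it vanishes on the images of the $F_i$, $i\in Y$. Let $y$ be a primitive vector of weight $\mu$, and suppose that $\cK_0y$ has a nonzero component of weight $\nu$. That component is primitive, so some primitive functional $\eta$ of weight $\nu$ is nonzero on it.

In \eqref{eq:slice}, the terms with $h(\beta_p)+h(\beta_r)>0$ vanish by the maximality of $d$. The other terms with $(\beta_p,\beta_r)\ne(0,0)$ vanish by primitivity. So $K_{\mu+\nu}\in\cB$, and $\bar\nu=\theta\bar\mu$ by \eqref{eq:corner}.

Primitive vectors generate $V[z^{\pm1}]$ over $\U_Y$. We conclude that $\cK_0$ maps the weight space $\mu$ into the weight space $\nu$ determined by
\[
\bar\nu=\theta\bar\mu,\qquad h(\nu)=d-h(\mu).
\]
The assignment $\mu\mapsto\nu$ is injective. Hence $\ker\cK_0$ is spanned by weight vectors.

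\smallskip
\emph{Step 3: slices of degree $d-1$.} Let $j\notin Y$, and let $N\subset V[z^{\pm1}]$ be a $\U_Y$-submodule spanned by weight vectors, with $\cK_0E_jN\ne0$. We claim that $\cK_0N\ne0$ and that
\begin{equation}\label{eq:goursat}
F_jK_j+m+\kappa_j\in\cB K_j .
\end{equation}
Here $\kappa_j\in\F$, and $m$ is a nonzero weight vector in some $M_k^+$, $k\notin Y$, whose weight has image $-\theta\bar\alpha_j$ in $\fh$.

Some primitive functional $\eta$, of weight $\nu$ say, is nonzero on the $\U_Y$-module $\U_Y\cK_0E_jN$. The module $N$ is generated over $\U_Y^-$ by primitive vectors. Moving the $F_i$ to the left, we find a primitive $y\in N$ of some weight $\mu$, and $e\in\U^+_\beta$ with $\beta\in\alpha_j+Q_Y$, such that $\eta(\cK_0ey)\ne0$. Thus $h(\mu)+h(\nu)=d-1$ and $\bar\nu=\theta(\bar\mu+\bar\beta)$.

By Step 2 and primitivity, the only terms of $s(\eta,y)$ which survive have
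\[
(\beta_p,\beta_r)=(\beta,0),\quad(0,\gamma)\quad\text{or}\quad(0,0).
\]
Here $\gamma$ is determined by $h(\gamma)=1$ and $\bar\gamma=-\theta\bar\beta$. The terms of the second kind involve only $\cK_0y$. Remove the factor $K_{\mu+\beta+\nu}\in\cB$ and multiply on the right by $K_\beta$. Lemma~\ref{lem:ad} then gives
\[
m^-+m^++c\in\cB K_\beta=\cB K_j .
\]
In this expression $c\in\F$, the element $m^-\in M_j^-$ is nonzero of weight $-\beta$, and $m^+$ is either zero or has weight $\gamma$ in some $M_k^+$. Moreover $m^+=0$ if $\cK_0y=0$.

The space $\cB K_j$ is stable under $\ad(\U_Y)$. As $M_j^-$ is simple, some element of $\U_Y^+$ of weight $\beta-\alpha_j$ sends $m^-$ to $F_jK_j$. Applying it yields \eqref{eq:goursat}, with $m$ of weight $\gamma+\beta-\alpha_j$. This weight has image $-\theta\bar\alpha_j$. If $m$ were zero, then $j$ would lie in $Y_F=Y$. So $m\ne0$, and therefore $\cK_0y\ne0$.

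\smallskip
\emph{Step 4: $\cK_0$ is bijective.} Applied to $N=\ker\cK_0$, Step 3 shows that $N$ is stable under $E_j$ for $j\notin Y$. It is also stable under $\U_Y$ and $z^{\pm1}$. So $N=V'[z^{\pm1}]$, where $V'$ is a submodule by Lemma~\ref{lem:borel}. Since $\cK_0\ne0$, we get $V'=0$. As $\dim V=\dim W$, the map $\cK_0$ is bijective.

\smallskip
\emph{Step 5: the datum.} Each $E_j$ acts nontrivially on $V$. Otherwise all weights would be orthogonal to $\alpha_j$, so the generators at adjacent nodes would act by zero too, and $V$ would be trivial by connectedness. Hence Step 3 applies to $N=V[z^{\pm1}]$ for every $j\notin Y$.

For $i\in Y$, applying $\ad(E_i)$ to \eqref{eq:goursat} gives $\ad(E_i)m\in\cB K_j$. If this element were nonzero, then $E_k\in\cB K_j$ by the simplicity of $M_k^+$. Now $-\theta\bar\alpha_j-\bar\alpha_k$ lies in the image of $Q_Y$, so $\bar\alpha_j-\bar\alpha_k\in\ft$. We would get $K_k^{-1}E_k\in\cB$, although $k\notin Y_E$. Therefore $m$ is a highest weight vector. Thus $m=\vs_jT_{w_Y}(E_k)$ with $\vs_j\ne0$, and $-\theta\bar\alpha_j=w_Y\bar\alpha_k$.

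It follows that $\tau=-w_Y\theta$ is an isometric involution which permutes the $\bar\alpha_i$, with $\tau j=k$. By the grading of $\cB$, we may take $\kappa_j=0$ unless $\bar\alpha_j\in\fa$. In that case $w_Y\alpha_{\tau j}-\alpha_j$ is a multiple of $\delta$ on which $h$ vanishes, so it is zero and $j\in\Is$. We have found a datum with $\Ib=Y$ and $\Ui\subset\cB$. It is admissible by Proposition~\ref{prop:adm}.

\smallskip
\emph{Step 6: uniqueness.} Let $\cK'\ne0$ be another $\Ui$-linear map, with top degree $d'$ and leading term $\cK'_0$. Then $\cK_0'$ commutes with $\U_Y$. For $j\notin Y$, the part of degree $d'+1$ in $\cK'B_j=B_j\cK'$ reads
\[
\cK_0'F_j=\vs_jT_{w_Y}(E_{\tau j})K_j^{-1}\cK_0' .
\]
The same holds for $\cK_0$. So $A=\cK_0^{-1}\cK'_0$ commutes with $z$ and with all $F_k$, $k\in\I$, and so does each weight component of $A$.

Specialize a nonzero component at $z=1$. By Lemma~\ref{lem:borel} its kernel is zero, so its weight in $\fh$ is zero. By the same lemma, applied to an eigenspace, it is a scalar. Since $A$ is homogeneous for $h$, we get $A=cz^n$. Then $\cK'-cz^n\cK$ has smaller top degree than $\cK'$. Repeating this gives $\cK'\in\F((z))\cK$.

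Finally, the intertwining conditions are linear equations over $\F(z)$. Their one-dimensional solution space is therefore spanned by a rational matrix.
\end{proof}

\begin{remark}
Theorem~\ref{thm:spectral} passes from a solution to a datum. We have not addressed the opposite direction in the spectral case; solutions are constructed from affine $\imath$quantum groups in \cite{AV25a}.
\end{remark}

\end{document}
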